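\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathbb S^1}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\tw}{\tilde\omega}
\newcommand{\vs}{\varsigma}
\newcommand{\mc}{\mathcal}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Pinch-off of an inextensible string]{The Pinch-Off of an Inextensible String\\ Is Stable with Codimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Computations of Thess, Zikanov and Nepomnyashchy show a loop on a planar inextensible string shrinking to a point in finite time. We determine the stability of an explicit self-similar solution that has the observed rates. Apart from symmetries, it has exactly one unstable mode, and this mode breaks the reflection symmetry of the loop. For closed strings we deduce that the singularity occurs for an open set of symmetric data. Without symmetry, the nearby data whose solutions follow the profile form a Lipschitz hypersurface. The spectral analysis is exact and is not computer-assisted.
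\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Problem Formulation}
A perfectly flexible, inextensible closed string moving in $\R^2=\mathbb C$ obeys
\begin{equation}\label{string}
X_{tt}=(\sigma X_s)_s,\qquad |X_s|=1,\qquad s\in\Sc=\R/2\pi\mathbb Z .
\end{equation}
The tension $\sigma$ is the Lagrange multiplier of the constraint, like the pressure in an ideal fluid. As usual in this model, the string may cross itself.

Thess, Zikanov and Nepomnyashchy \cite{TZN} proposed \eqref{string} as a model of the blow-up problem for the Euler equations. They observed numerically that a loop closes off at a finite time $T$, with
\begin{equation}\label{rates}
\sup_s|X_{st}|\simeq (T-t)^{-1},\qquad \sup_s|X_{ss}|\simeq (T-t)^{-3/2}.
\end{equation}
We ask whether such a singularity survives perturbation of the initial data. We show that it survives all small perturbations that keep the reflection symmetry of the loop, and that in general it survives exactly on a hypersurface.

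\subsection{Angle Variable Reduction and Main Results}
We follow the strategy used by Garc\'ia-Ju\'arez, Kuo and Mori \cite{GKM} for an inextensible interface in Stokes flow. We pass to the tangent angle, solve a tension determination problem at each time, and treat the resulting nonlocal terms as lower order in a Duhamel formula with time weights. Here the evolution is hyperbolic, and the weights degenerate at the final time.

Write $X_s=e^{i\theta}$, $\kappa=\theta_s$, $\omega=\theta_t$ and $U=(\kappa,\omega)$. Then \eqref{string} becomes
\begin{equation}\label{sys}
\kappa_t=\omega_s,\qquad \omega_t=\sigma\kappa_s+2\sigma_s\kappa,\qquad -\sigma_{ss}+\kappa^2\sigma=\omega^2 .
\end{equation}
We take data in $\mc H=\{U\in H^4(\Sc)^2:\oint\kappa=2\pi,\ \omega\not\equiv0\}$. Closed strings form the subset $\mc D$ on which
\[
\mc C(U):=\Big(\oint e^{i\theta}ds,\ \oint\omega e^{i\theta}ds\Big)=0 .
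\]
It is invariant because $(e^{i\theta})_{tt}=(\sigma e^{i\theta})_{ss}$. We call $U$ \emph{symmetric} if $\kappa$ is even and $\omega$ is odd, and \emph{antisymmetric} if the parities are reversed.

The tension is positive and two derivatives smoother than $U$, so \eqref{sys} is a symmetrizable hyperbolic system and the usual iteration gives a unique local solution in $C_tH^4$. It continues as long as $\nm U_{H^4}$ and $1/\min\sigma$ stay bounded. Under such bounds it depends continuously on the datum in $H^3$, and it is smooth if the datum is. See \cite{IT2} for the local theory of closed strings.

For $t<0$ put $\tau=-t$ and $\vs=-\log\tau$, and define $\zeta,\rho,R$ by
\[
s=\zeta^3+3\tau\zeta,\qquad \rho=\tau+\zeta^2,\qquad R=\sqrt{\zeta^2+6\tau}.
\]
The self-similar solution that we study is
\begin{equation}\label{profile}
\theta^*=2\arctan\frac{\sqrt5\,\zeta}{R},\quad \sigma^*=\frac{27\tau+45\zeta^2}{2},\quad
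\kappa^*=\frac{2\sqrt5\,\tau}{3\rho^2R},\quad \omega^*=\frac{\sqrt5\,s}{\rho^2R}.
\end{equation}
It is a loop of size $\tau^{3/2}$ on an infinite string, and it has the rates \eqref{rates}. We verify the formula in Section \ref{sec2} and claim no priority for it. Our subject is its stability.

To place the loop on a closed string, fix an even cutoff $\chi$ with $\chi=1$ on $[-1,1]$ and support in $(-2,2)$, and set
\[
\theta^a=\chi\theta^*+\theta^o(s)+t\,\omega^o(s),\qquad U^a=(\theta^a_s,\theta^a_t).
\]
Here $\theta^o,\omega^o$ are smooth, odd and zero on $[-1,1]$, and $\theta^o-s$ and $\omega^o$ are periodic. We choose them so that $\mc C(U^a)=0$ at $t=0$. This is possible because $\int_0^1\cos\theta^*(s,0)ds=-2/3$ and $\pi-1>2/3$. On $\Sc$ we replace $\rho$ by $\chi\rho+1-\chi$.

On $\R$ or $\Sc$ we use the scale-invariant norms
\[
\nm f_{k,\beta}^2=\sum_{j\le k}\int|\rho^{3j/2}\p_s^jf|^2\Big(\frac\tau\rho\Big)^{2\beta}\frac{ds}{\rho^{3/2}} .
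\]
The norm $\nm f_{k,\ul}$ is obtained by taking $\beta=0$, integrating over a shell $\{2^i\le\rho\le2^{i+2}\}$, and taking the supremum over $i$. For pairs we set $\nm{(\tk,\tw)}=\nm{\rho^{3/2}\tk}+\nm{\rho\tw}$.

In the variables $y=s/\tau^{3/2}$ and $\vs$, the linearization of \eqref{sys} at \eqref{profile} generates a semigroup $e^{\vs\mc L}$ on the space $\mc X$ of pairs with finite $\nm\cdot_{2,1/4}$ norm (Section \ref{semi}).

\begin{thm}\label{thmL}
The spectrum of $\mc L$ in $\{\re\Lambda\ge0\}$ consists of four algebraically simple eigenvalues,
\[
0,\qquad 1,\qquad \Lambda_*\in(1.2,\,1.25),\qquad \tfrac32 .
\]
The eigenvalues $0$, $1$ and $\frac32$ come from time dilation, time translation and translation in $s$. The eigenvector of $\Lambda_*$ is antisymmetric. There is $\eta\in(0,\frac1{10})$ such that $\nm{e^{\vs\mc L}}\le Ce^{-2\eta\vs}$ on the complementary spectral subspace.
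\end{thm}

\begin{defn}\label{near}
A solution with datum at $t=-\tau_0$ \emph{stays $\delta$-near the profile} if there are $T,s_*$ with $|T|\le\delta\tau_0$ and $|s_*|\le\delta\tau_0^{3/2}$ such that it exists on $[-\tau_0,T)$ and
\[
\nm{U(\cdot+s_*,T+t)-U^a(\cdot,t)}_{4,\ul}\le\delta\qquad\text{for } -\tau_0-T\le t<0 .
\]
\end{defn}

\begin{thm}\label{thmN}
There is $\delta>0$ such that, for every sufficiently small $\tau_0$, there are a smooth symmetric $U_0\in\mc D$ and a neighborhood $\mc U\subset\mc H$ of $U_0$ with the following properties. Let $\mc M$ be the set of data in $\mc U$ whose solutions stay $\delta$-near the profile.
\begin{enumerate}
\item $\mc M$ contains every symmetric datum in $\mc U$.
\item $\mc M$ is a Lipschitz hypersurface of $\mc U$, and $\mc M\cap\mc D$ is a Lipschitz hypersurface of $\mc U\cap\mc D$.
\item For each datum in $\mc M$ there are $T,s_*$ and $\gamma>0$ such that, with $\tau=(T-t)/\gamma$,
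\[
\tau^{3/2}|\kappa(s_*+s,t)-\kappa^a(s,-\tau)|+\tau|\gamma\,\omega(s_*+s,t)-\omega^a(s,-\tau)|\le C\tau^\eta
\]
for all $s$. In particular \eqref{rates} holds. At time $T$ the string has a corner at $s_*$, across which $\theta$ jumps by $4\arctan\sqrt5$.
\end{enumerate}
\end{thm}

Thus the pinch-off is stable among symmetric strings, while an open dense set of data in $\mc U\cap\mc D$ moves away from it. The theorem concerns planar motions near \eqref{profile}. It does not describe a solution after it has left the neighborhood, nor does it exclude other singularities.

\subsection{Historical Considerations and Related Problems}
Preston \cite{Pr} proved local well-posedness for a whip and singled out the closing of a loop as the likely blow-up mechanism. The angle formulation of \eqref{string} appears there. Iguchi and Takayama treated the hanging string \cite{IT1}. For closed strings they recently proved that no singularity of the velocity or tension precedes one of the curvature \cite{IT2}. Generalized solutions are constructed in \cite{SV}. The computations of \cite{TZN} were reproduced and extended by Cross \cite{Cr}. We know of no earlier stability or instability theorem for a singularity of \eqref{string}. The tension determination problem in Stokes flow is studied in \cite{KLMR,GKM}.

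Several tools come from the theory of self-similar blow-up. The passage from mode stability to nonlinear stability is in the spirit of Donninger \cite{Do}. Damping of high derivatives combined with a topological shooting argument is used by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Recurrences for Taylor coefficients were applied to mode stability by Bizo\'n \cite{Bi} and by Costin, Donninger and Glogi\'c \cite{CDG}. Those works treat second-order equations. Ours is of fourth order and carries a condition at infinity from the tension. The new ingredient is a discrete energy inequality for the resulting four-term recurrence (Lemma \ref{tail}), which allows an exact count of the eigenvalues.

\section{Calculus Estimates}\label{sec2}
We write $z=\zeta/\sqrt\tau$ and $x=z^2$, so that $y=z(x+3)$. We have $\zeta_s=1/(3\rho)$, $\zeta_t=\zeta/\rho$ and $\rho\simeq\tau+|s|^{2/3}$. The functions $\rho,\sigma^*,\kappa^*,\omega^*$ are smooth on $\{\tau\ge0\}\setminus\{(0,0)\}$ and homogeneous. Hence they satisfy
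\begin{equation}\label{symbol}
|\p_s^j\p_t^lf|\le C_{jl}\,\rho^{a-l-3j/2}\qquad\text{with } a=1,\,1,\,-\tfrac32,\,-1\text{ respectively}.
\end{equation}

\begin{lemma}\label{prof}
The functions \eqref{profile} solve \eqref{sys}, and
\begin{equation}\label{repul}
|\sigma^*_s|/\sqrt{\sigma^*}\le\frac3{2\tau},\qquad \sigma^*_t/\sigma^*\le\frac1\tau .
\end{equation}
\end{lemma}
\begin{proof}
We have $\sigma^*_s=15\zeta/\rho$ and $\sigma^*_{ss}=5(\tau-\zeta^2)/\rho^3$. The tension equation is then the identity $6\tau^3+10\tau^2\zeta^2-s^2=(\tau-\zeta^2)\rho R^2$. Write $\sigma^*=\tau\Sigma(y)$, $\kappa^*=\tau^{-3/2}K(y)$ and
\[
W=\Sigma-\tfrac94y^2=\tfrac94(1+x)(1-x)(x+6).
\]
The equation for $\omega$ reads $-WK_y/K=2\Sigma_y-\frac{15}4y$, and both sides equal $\frac{15z(1-x)(x+5)}{4(1+x)}$. The bounds \eqref{repul} amount to $100x\le(1+x)^2(13.5+22.5x)$ and $\frac{45x}{1+x}\le27+22.5x$, which hold for $x\ge0$.
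\end{proof}

Rescaling each shell to unit size and using the one-dimensional Sobolev inequalities gives the next lemma.

\begin{lemma}\label{calc}
Let $k\ge1$. Then $\nm{fg}_{k,\beta}\le C\nm f_{k,\ul}\nm g_{k,\beta}$, and
\[
|\rho^{3j/2}\p_s^jf|\le C\min\{\nm f_{k,\ul},(\rho/\tau)^\beta\nm f_{k,\beta}\}\qquad(j<k).
\]
The usual interpolation inequalities in $k$ hold for fixed $\beta$. If $\beta>0$, then $\nm f_{k,\beta}\le C\nm f_{k,\ul}$. At fixed $\tau$, the norm $\nm\cdot_{1,3/8}$ is compact with respect to $\nm\cdot_{2,1/4}$.
\end{lemma}

\section{Tension Estimates}

\begin{prop}\label{green}
On $\R$ or $\Sc$, assume $\nm{\rho^{3/2}\kappa}_{4,\ul}\le C_0$ and $\int_{|s|\le\tau^{3/2}}\kappa^2\ge\tau^{-3/2}/C_0$. Then the Green function of $-\p_s^2+\kappa^2$ satisfies
\begin{equation}\label{G}
0\le G(s,s')\le C\min\{\rho(s),\rho(s')\}^{3/2}.
\end{equation}
For $0\le k\le4$ and $0\le\beta<\frac12$, the solution $\psi=Gf$ satisfies $\nm{\psi/\rho}_{k+2,\beta}\le C\nm{\rho^2f}_{k,\beta}$, and likewise in the $\ul$ norms. On $\R$ it is the only solution with $\psi_s\to0$ at $\pm\infty$.
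\end{prop}
\begin{proof}
The lower bound on $\kappa$ gives $\psi(s)^2\le C\rho(s)^{3/2}\int(\psi_s^2+\kappa^2\psi^2)$. So $G$ exists by the Lax--Milgram lemma, and $G(s,s)\le C\rho^{3/2}$. The maximum principle and the symmetry of $G$ give \eqref{G}.

Consider the map $\rho^{2-\beta}f\mapsto\rho^{-1-\beta}\psi$. With respect to the measure $\rho^{-3/2}ds$, its kernel is at most $C(\rho'/\rho)^{1+\beta}$ for $\rho'\le\rho$ and $C(\rho/\rho')^{1/2-\beta}$ for $\rho'\ge\rho$. Each shell has bounded measure, so Schur's test gives the undifferentiated estimate. Interior regularity on each shell gives the derivatives.

On $\R$, both $f$ and $\kappa^2\psi$ are integrable in our applications, where $\kappa=\kappa^*$. Hence $\psi_s$ has limits, and they vanish by the estimate just proved. Uniqueness follows from the maximum principle.
\end{proof}

Let $\sigma^a$ be the tension of $U^a$. Then $U^a$ solves \eqref{sys} up to the error
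\[
\mc E=\sigma^a\kappa^a_s+2\sigma^a_s\kappa^a-\omega^a_t .
\]

\begin{prop}\label{tens}
Let $\varepsilon$ and $\tau$ be small, and let $\nm{U-U^a}_{4,\ul}\le\varepsilon$. Then the tension of $U$ satisfies
\begin{equation}\label{sig}
\sigma\simeq\rho,\qquad \Big\lVert\frac{\sigma-\chi\sigma^*}{\rho(\varepsilon+\rho^{1/2})}\Big\rVert_{6,\ul}\le C .
\end{equation}
If $U$ is a solution, then also
\begin{equation}\label{sigt}
|\p_t(\sigma-\chi\sigma^*)|\le C\big(\varepsilon\log(e\rho/\tau)+\rho^{1/2}\big).
\end{equation}
Finally, $\nm{\rho^2\mc E}_{4,3/4}\le C\tau^{1/2}$.
\end{prop}
\begin{proof}
Put $f=(-\p_s^2+\kappa^2)(\sigma-\chi\sigma^*)$. For $|s|\le1$ we have $f=\omega^2-\omega^{*2}-(\kappa^2-\kappa^{*2})\sigma^*=O(\varepsilon\rho^{-2})$, and elsewhere $f=O(1)$. The same holds for four scaled derivatives in $L^2$ of each shell. So \eqref{G} and interior regularity give the second estimate in \eqref{sig}.

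It follows that $\sigma\simeq\rho$ where $\rho\le\rho_0$, for a small constant $\rho_0$. On the remaining arc $\kappa$ is bounded, $-\sigma_{ss}+\kappa^2\sigma\ge0$, and $\sigma\ge c$ at the endpoints. Comparison gives $\sigma\ge c'$ there.

Next, $(-\p_s^2+\kappa^2)\p_t(\sigma-\chi\sigma^*)=f_t-2\kappa\kappa_t(\sigma-\chi\sigma^*)$. By \eqref{sys} and \eqref{sig} the right side is $O((\varepsilon+\rho^{1/2})\rho^{-3})$. Summing \eqref{G} over shells gives \eqref{sigt}. Lastly, \eqref{sig} with $\varepsilon=0$ gives $\nm{\rho^{3/2}\mc E}_{4,\ul}\le C$, which implies the bound on $\mc E$.
\end{proof}

\section{Linear Stability}

\subsection{Energy and Semigroup Estimates}\label{semi}
Let $V=(\tk,\tw)$ solve
\begin{equation}\label{lin}
\tk_t=\tw_s,\qquad \tw_t=\sigma\tk_s+2\sigma_s\tk+H .
\end{equation}
Either $\sigma=\sigma^*$ on $\R$, and we put $\epsilon=0$, or $\sigma$ is the tension of a solution as in Proposition \ref{tens}, and we put $\epsilon=\varepsilon+\tau^{1/2}$.

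\begin{lemma}\label{energy}
For $2\le k\le4$ there is $N_k\simeq\nm V_{k,1/4}$ such that
\begin{equation}\label{E1}
\frac{dN_k^2}{d\vs}\le-\Big(\frac12-C\epsilon\Big)N_k^2+CN_k\big(\nm V_{k-1,3/8}+\nm{\rho^2H}_{k,3/4}\big).
\end{equation}
For $0<\eta<\frac1{10}$ there is $N_*\simeq\tau^{-\eta/2}\nm V_{4,\eta/2}$ such that
\begin{equation}\label{E2}
\frac{dN_*^2}{d\vs}\le C\tau^{-\eta}N_4\big(N_4+\nm{\rho^2H}_{4,3/4}\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $c=\sqrt\sigma$ and $\mathfrak e_j=(\p_s^j\tw)^2+\sigma(\p_s^j\tk)^2$. For a weight $g>0$, integration by parts gives
\[
\frac d{dt}\int g\,\mathfrak e_j\le\int g\,\mathfrak e_j\Big[\frac{g_t+c|g_s|}g+(j+1)\frac{|\sigma_s|}c+\frac{(\sigma_t)_+}\sigma\Big]+2\int g\,\p_s^j\tw\,(\p_s^jH+R_j),
\]
where $R_j$ is a combination of the terms $\p_s^i\sigma\,\p_s^{j+1-i}\tk$ with $2\le i\le j+1$.

Take $r=M\tau+\rho$, $g=\tau^{1/2}r^{3j}$ and $N_k^2=\sum_{j\le k}\int g\,\mathfrak e_j$. We have $r_t+c|r_s|\le-M+C$. For $j=k$ and $\sigma=\sigma^*$, \eqref{symbol} and \eqref{repul} bound the bracket by
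\[
-\frac1{2\tau}+\frac1r\Big(-3kM+\frac{3k+5}2M+C\Big).
\]
Since $k\ge2$, this is at most $-1/(2\tau)$ for a large fixed $M$. In the second case, \eqref{sig} and \eqref{sigt} add at most $C\epsilon/\tau$. For $j<k$ the bracket exceeds this bound by at most $C/\rho=C\tau^{-1}(\tau/\rho)$. The terms with $R_j$ and $H$ carry the same factor $\tau/\rho$. This proves \eqref{E1}.

For \eqref{E2} take $g=\rho^{3j+1/2-\eta}$. The bracket is then at most $C\rho^{-1}\log(e\rho/\tau)\le C\tau^{-1}(\tau/\rho)^{1/2}$, and the other terms are treated as before.
\end{proof}

The linearization at \eqref{profile} is \eqref{lin} with $\sigma=\sigma^*$ and
\begin{equation}\label{linH}
H=\psi\kappa^*_s+2\psi_s\kappa^*,\qquad -\psi_{ss}+\kappa^{*2}\psi=2\omega^*\tw-2\sigma^*\kappa^*\tk,\qquad\psi_s(\pm\infty)=0 .
\end{equation}
By Proposition \ref{green}, $\nm{\rho^2H}_{2,3/4}\le C\nm V_{1,3/8}$. So $H$ is a bounded perturbation of a wave equation whose speed grows sublinearly, and the Cauchy problem is well posed. By scale invariance,
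\begin{equation}\label{resc}
v(y,\vs)=(\tau^{3/2}\tk,\ \tau\tw)(\tau^{3/2}y,-\tau)
\end{equation}
evolves by a $C_0$-semigroup $e^{\vs\mc L}$ on $\mc X$. It commutes with the reflection.

\begin{prop}\label{qc}
For each $b>-\frac14$, the spectrum of $\mc L$ in $\{\re\Lambda\ge b\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace the semigroup is $O(e^{b\vs})$.
\end{prop}
\begin{proof}
By \eqref{E1},
\[
\nm{e^{\vs\mc L}v}_{\mc X}\le Ce^{-\vs/4}\nm v_{\mc X}+C\int_0^\vs\nm{e^{\vs'\mc L}v}_{1,3/8}\,d\vs' .
\]
The integral tends to zero along weakly null sequences, by Lemma \ref{calc} and dominated convergence. So the essential norm of $e^{\vs\mc L}$ is at most $Ce^{-\vs/4}$. The statement is the standard consequence of an essential growth bound of at most $-\frac14$; see \cite[Cor.~IV.2.11, Thm.~V.3.1]{EN}.
\end{proof}

\subsection{Reduction to a Recurrence}
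For a solution with $\kappa>0$ we may use $(\theta,t)$ as independent variables. Let $\mathbf T=e^{i\theta}$, $\mathbf N=i\mathbf T$ and $P=s-X\cdot\mathbf T$. Differentiating, with time derivatives taken at fixed $\theta$, we find
\[
P_\theta=-X\cdot\mathbf N,\qquad s=P+P_{\theta\theta},\qquad P_t=-X_t\cdot\mathbf T,\qquad P_{tt}=-\sigma_s .
\]
The tension equation becomes $\sigma=s_t^2-s_\theta P_{\theta tt}$, and therefore
\begin{equation}\label{Peq}
s_\theta P_{tt}+(s_t^2-s_\theta P_{\theta tt})_\theta=0 .
\end{equation}
Conversely, these formulas turn a solution of \eqref{Peq} into a solution of \eqref{sys}. For the profile, $P=-20\tau^{3/2}z/(1+x)$ and $d\theta/dz=2\sqrt5/((1+x)\sqrt{x+6})$. Fixing $\theta$ is the same as fixing $z$.

Call a function \emph{quasi-homogeneous of degree $a$} if it is a finite sum of terms $\tau^a(\log\tau)^jg_j(z)$. Consider a generalized eigenvector of $\mc L$, of one parity, with eigenvalue $\Lambda$ and $\re\Lambda\ge0$. Put
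\[
\nu=2\Lambda,\qquad m=3-\nu,\qquad \mu=m/2 .
\]
The corresponding solution is $(\varphi_s,\varphi_t)$, with $\varphi\in H^3_{\rm loc}$ quasi-homogeneous of degree $-\Lambda$. Since $(\varphi\mathbf N)_{tt}=(\psi\mathbf T+\sigma^*\varphi\mathbf N)_{ss}$, there is $Y$ of degree $\mu$ with
\[
Y_s=\varphi\mathbf N,\qquad Y_{tt}=(\psi\mathbf T+\sigma^*\varphi\mathbf N)_s .
\]
The associated variation of $P$ at fixed $\theta$ is $Q=-Y\cdot\mathbf T$. It solves the linearization of \eqref{Peq}, and
\begin{equation}\label{Qphi}
S:=Q+Q_{\theta\theta}=-\varphi/\kappa^*,\qquad \psi_s=-Q_{tt}-\sigma^*_{ss}S .
\end{equation}

Write $Q=\hat q/(1+x)$, and suppose first that $\hat q=\tau^\mu q(z)$. At $\tau=1$ the linearization of \eqref{Peq}, divided by $s_\theta$, is
\[
WS_{yy}+3(\mu-\tfrac32)yS_y+3\mu S+\mu(\mu-1)\big(Q-(s_\theta Q_\theta)_\theta/s_\theta\big)=0 .
\]
With primes denoting $d/dz$, we compute
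\begin{align*}
20S&=(1+x)(x+6)q''-z(x+11)q'+8q,\\
60S_y&=h:=(x+6)q'''+3zq''-3q',\\
20\big(Q-(s_\theta Q_\theta)_\theta/s_\theta\big)&=-(1+x)(x+6)q''-z(4x+14)q'+(10x+32)q .
\end{align*}
Hence
\begin{multline}\label{ode}
(1-x)(x+6)h'+2(m-3)z(x+3)h+m(8-m)(1+x)(x+6)q''\\
-2mz\big[(2m-1)x+7m+19\big]q'+2m\big[5(m-2)x+16m-8\big]q=0 .
\end{multline}
Its singular points $z=\pm1,\pm i\sqrt6,\infty$ are all regular. At infinity the indicial roots for $q\sim z^b$ are $b=2,-5,m,m-2$.

If logarithms are present, we let $\hat q$ be the vector formed by a basis of a finite-dimensional, scaling-invariant space of solutions. Then $m$ is replaced by a matrix with a single eigenvalue, and all identities polynomial in $m$ remain valid. In estimates and exponents, $m$ and $\mu$ then refer to that eigenvalue.

Put $w=\zeta/R\in(-1,1)$ and $\hat q=R^mf(w)$. With $D=(1-w^2)\p_w+mw$ we have, at $\tau=1$, $q'=R^{m-1}Df$ and $h=R^{m-1}(D^3-4D)f$. Equation \eqref{ode} becomes
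\begin{multline*}
\big[(1-7w^2)(D-w)+6(m-3)w(1+w^2)\big](D^3-4D)f+m(8-m)(1+5w^2)(D-w)Df\\
-2mw\big[7m+19+5(m-5)w^2\big]Df+4m\big[8m-4+(7m-26)w^2\big]f=0 .
\end{multline*}
Using $Dw^k=kw^{k-1}+(m-k)w^{k+1}$, one finds that the left side is $(1-w^2)^2\mathfrak Lf$, where $\mathfrak L$ has polynomial coefficients and leading term $(1-7w^2)(1-w^2)^2\p_w^4$. For $f=\sum f_kw^k$ and $n=k-m$, the coefficient of $w^k$ in $\mathfrak Lf=0$ is
\begin{multline}\label{frec}
(k+4)(k+3)(k+2)(k+1)f_{k+4}-(k+2)(k+1)\big[(n+1)(n+8k+13)-1\big]f_{k+2}\\
+n\big[(2k+1)n^2+(13k^2+13k+43)n+22(2k+1)\big]f_k\\
-n(n-1)(n-2)(n+6k-4)f_{k-2}=0,
\end{multline}
with $f_{-1}=f_{-2}=0$. We call this equation \emph{row $k$}.

Let $\xi=1-w$. Up to a nonzero factor and terms that gain a power of $\xi$, the operator $\mathfrak L$ equals $(\xi\p_\xi-\mu+3)(\xi\p_\xi-\mu-\frac12)\p_\xi^2$, and it preserves holomorphy at $\xi=0$. By Frobenius theory, $f$ is a convergent sum of terms $\xi^a\log^j\xi$. In each class of exponents modulo $\mathbb Z$, the lowest non-holomorphic term must then have $a=\mu-1$ or $a=\mu+\frac52$. We call $\hat q$ \emph{admissible} if it is analytic for $z\in\R$ and the first case does not occur.

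\begin{lemma}\label{adm}
Every generalized eigenvector with $\re\Lambda\ge0$ comes from an admissible $\hat q$. For admissible $\hat q$ and every $\varepsilon>0$, we have $f_k=O(k^{-\re\mu-7/2+\varepsilon})$.
\end{lemma}
\begin{proof}
By \eqref{Qphi}, $q\in H^5_{\rm loc}\subset C^4$. Near $z=1$, the vector $Z=(q,q',q'',h)$ solves $(z-1)Z'=A(z)Z$ with $A$ analytic. The eigenvalues of $A(1)$ are $0$ and $4(m-3)/7$, and have nonpositive real part. Since $Z\in C^1$ we have $A(1)Z(1)=0$, so there is an analytic solution with the same value at $1$. The difference is $O(z-1)$, and hence vanishes by Gronwall's inequality. The same holds at $z=-1$.

Now expand $\hat q$ as $\zeta\to\infty$ in terms $\tau^a\zeta^b$ times logarithms, noting that $\xi\sim3\tau/\zeta^2$. The exponent $\mu-1$ produces a term $\zeta^2g(\tau)$ with $g''\ne0$. Every other term has $\re b<2$, or is independent of $\tau$. By \eqref{Qphi}, a term $\tau^a\zeta^b$ contributes
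\begin{equation}\label{far}
-a(a+b-1)\tau^{a-1}\zeta^{b-2}+O(\zeta^{b-4})
\end{equation}
to $\psi_s$. Logarithmic terms are handled by differentiating in $a$ and $b$. Thus $\psi_s\to-(\tau g)''$, and \eqref{linH} forces $g=c_0/\tau+c_1$. If $c_0\ne0$, then $\mu=0$. In that case we remove the term by subtracting from $Q$ a multiple of $\cos\theta$ or $\sin\theta$, according to parity. This translates $Y$ and does not change $\varphi$.

If $\hat q$ is admissible, then $f$ is holomorphic on $\mathbb C$ slit along $(-\infty,-1]\cup[1,\infty)$. Near $\pm1$ it is a holomorphic function plus $O(|1\mp w|^{\re\mu+5/2-\varepsilon})$. The transfer theorem of \cite{FO} states that such a singular part of order $a$ gives Taylor coefficients $O(k^{-a-1})$.
\end{proof}

\subsection{A Discrete Energy Inequality}
Define $W_k$ by $W_4=W_5=1$ and $W_{k+2}=W_k(k-m)/(k+2)$, and set
\[
u_k=W_k^{-1}f_k,\qquad p_k=u_k-u_{k+2},\qquad d_k=kp_{k-2}-(k+1)p_k .
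\]
For $k\le3$, $W_k^{-1}$ is a polynomial in $m$. For large $k$, $|W_k|\simeq k^{-\re\mu-1}$. So Lemma \ref{adm} gives $u_k=O(k^{-2})$. Row $k$, divided by $(k+2)W_{k+2}$, becomes
\begin{equation}\label{urec}
\Pi\,d_k=Bu_k+kL\,p_{k-2}+(k+1)(n+2)d_{k+2},
\end{equation}
where $u_{-1}=0$ and
\[
\Pi=n^2+(6k+9)n+4k+2,\qquad B=32n+28k+16,\qquad L=14n+10k-2 .
\]
Let $k_0\in\{5,6\}$. Let $\mathfrak H$ be the Hilbert space of sequences $(u_k)$, indexed by $k=k_0-2,k_0,\dots$, with
\[
\sum_k\big(k^{-3/2}|u_k|^2+k^{1/2}|p_k|^2+k^{1/2}|d_{k+2}|^2\big)<\infty .
\]
It contains every sequence that is $O(k^{-2})$.

\begin{lemma}\label{tail}
There is $\varepsilon_0>0$ such that the following holds for $\re m<3+\varepsilon_0$. The solutions in $\mathfrak H$ of the rows $k\ge k_0$ are the multiples of one solution $\hat u(m)$ with $\hat u_{k_0-2}=1$. It is holomorphic in $m$, and $\varpi=\hat p_{k_0-2}$ and $\Delta=\hat d_{k_0}$ satisfy
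\begin{equation}\label{parab}
\re\varpi\ge|\Delta|^2/100 .
\end{equation}
\end{lemma}
\begin{proof}
Let $k\ge5$ and $\re n\ge k-3$, and put $J=\re(B\bar\Pi)$. We claim that
\begin{equation}\label{five}
\begin{gathered}
k|L|^2\le1.4J,\qquad k|B|^2\le11J,\qquad 190(k+1)|n+2|^2\le J,\\
k|L|\le3.7|\Pi|,\qquad (k+\tfrac12)|n+2|\le0.22|\Pi| .
\end{gathered}
\end{equation}
For real $n$ write $k=5+i$ and $n=2+i+j$ with $i,j\ge0$. Then
\[
L=76+24i+14j,\quad B=220+60i+32j,\quad \Pi=104+59i+7i^2+(43+8i)j+j^2,
\]
and all five inequalities hold coefficient by coefficient. For example, at $j=0$ the first one compares
\[
28880+24016i+6528i^2+576i^3\quad\text{with}\quad 1.4\,(22880+19220i+5080i^2+420i^3).
\]
For complex $n$ we have
\[
J=(B\Pi)(\re n)+(\operatorname{Im}n)^2(32\re n+164k+272),
\]
and the last factor is at least $196k+176$. This gives the first three inequalities. The zeros of $L$ and of $n+2$ lie between the two negative zeros of $\Pi$. So $L/\Pi$ and $(n+2)/\Pi$ have positive residues, and their moduli are at most their values at $\re n$. This gives the last two.

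Now define
\[
\Phi_k=\re(p_k\bar u_k)-\frac{|d_{k+2}|^2}{100},\quad X_1=\sqrt k\,|p_{k-2}|,\quad X_2=\frac{\sqrt J}{|\Pi|}|u_k|,\quad X_3=\frac{\sqrt{k+1}}{10}|d_{k+2}| .
\]
The definitions give
\[
k\Phi_{k-2}-(k+1)\Phi_k=X_1^2+X_3^2+\re(d_k\bar u_k)-k|d_k|^2/100 .
\]
By \eqref{urec} and \eqref{five},
\[
\re(d_k\bar u_k)\ge X_2^2-1.19X_1X_2-0.73X_2X_3,\qquad \tfrac1{10}\sqrt k|d_k|\le0.37X_1+0.332X_2+0.22X_3 .
\]
Hence $k\Phi_{k-2}-(k+1)\Phi_k$ is at least
\[
0.863X_1^2+0.889X_2^2+0.951X_3^2-1.436X_1X_2-0.877X_2X_3-0.163X_1X_3 .
\]
Minimizing in $X_3$ leaves at least $0.856X_1^2+0.686X_2^2-1.512X_1X_2$, so the form is positive definite. Lowering $\re n$ by $\varepsilon_0$ changes $J,|\Pi|,|B|,|L|,|n+2|$ by factors $1+O(\varepsilon_0)$, uniformly. So for small $\varepsilon_0$ and $\re m<3+\varepsilon_0$,
\begin{equation}\label{step}
k\Phi_{k-2}-(k+1)\Phi_k\ge c\,(X_1^2+X_2^2+X_3^2).
\end{equation}

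Multiply \eqref{step} by weights $\lambda_k\simeq k^{-1/2}$ satisfying $(k+2)\lambda_{k+2}=(k+1)\lambda_k$, and sum. The left side telescopes. For $u\in\mathfrak H$ the boundary term $k^{1/2}\Phi_k$ tends to zero along a subsequence. Also $J/|\Pi|^2\simeq1/k$, locally uniformly in $m$. We obtain
\begin{equation}\label{coer}
\Phi_{k_0-2}\ge c(m)\nm u^2_{\mathfrak H}.
\end{equation}
So $u_{k_0-2}=0$ forces $u=0$, and \eqref{parab} holds for a normalized solution.

For existence, set $u_k=1$ for $k\ge K$, and solve the rows $K,K-2,\dots,k_0$ backward. This is possible because the total coefficient of $p_{k-2}$ in \eqref{urec} is $k(n-1)(n+6k-4)\ne0$. Here $\Phi_K=0$, so \eqref{coer} holds with the norm truncated at $K$. Thus $u_{k_0-2}\neq0$, and the normalized sequences are bounded locally uniformly in $m$. Montel's theorem gives a holomorphic limit in $\mathfrak H$ as $K\to\infty$.
\end{proof}

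\subsection{Counting the Eigenvalues}
It remains to impose the rows $k<k_0$.

\emph{Odd $q$} ($k_0=5$). Rows $1$ and $3$ read
\begin{align*}
3(\nu-1)(\nu+20)p_1+(\nu^2+29\nu-20)u_3-8\nu p_3&=0,\\
4(8\nu+25)u_3+4(\nu^2+27\nu+14)p_3+4(\nu+2)d_5&=3(\nu-1)(\nu+14)p_1 .
\end{align*}
Insert $p_3=\varpi u_3$ and $d_5=\Delta u_3$. Up to a constant, the determinant is $(\nu-1)E_{\rm o}$, where $E_{\rm o}=a+b\varpi+c\Delta$ and
\[
a=\nu^3+75\nu^2+1126\nu+1720,\quad b=4(\nu^3+45\nu^2+526\nu+280),\quad c=4(\nu+20)(\nu+2).
\]

\emph{Even $q$} ($k_0=6$). Rows $0$, $2$ and $4$ read
\begin{align*}
(\nu^2+37\nu-98)p_0+(32\nu-80)u_2-3(\nu-1)p_2&=0,\\
(32\nu+40)u_2+3(\nu^2+23\nu-6)p_2-15(\nu+1)p_4&=2(\nu+7)(\nu-2)p_0,\\
32(\nu+5)u_4+5(\nu^2+35\nu+52)p_4+5(\nu+3)d_6&=4\nu(\nu+21)p_2 .
\end{align*}
Put $c_0=3\nu^3+270\nu^2+3601\nu-10666$. Eliminating $p_0$ from the first two rows gives
\[
\nu c_0\,p_2+(96\nu^3+1384\nu^2-3352\nu-1680)u_4-15(\nu+1)(\nu^2+37\nu-98)p_4=0 .
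\]
Up to a constant, the determinant is therefore $\nu E_{\rm e}$, where $E_{\rm e}=a+b\varpi+c\Delta$ and now
\begin{align*}
a&=32(3\nu^4+142\nu^3+1633\nu^2-334\nu-11548),\qquad c=(\nu+3)c_0,\\
b&=3\nu^5+363\nu^4+12499\nu^3+120565\nu^2-169510\nu-529936 .
\end{align*}

\begin{lemma}\label{zeros}
In $\{\re\nu\ge0\}$, $E_{\rm o}$ has no zero, and $E_{\rm e}$ has exactly one zero $\nu_*$. It is simple and lies in $(2.4,2.5)$.
\end{lemma}
\begin{proof}
Suppose that, at some $\nu$,
\begin{equation}\label{crit}
\re(a\bar b)>25|c|^2 .
\end{equation}
For $0\le\vartheta\le1$, \eqref{parab} and $|c\Delta/b|\le25|c/b|^2+|\Delta|^2/100$ give
\begin{equation}\label{pos}
\re\big[(a+\vartheta b\varpi+\vartheta c\Delta)/b\big]>0 .
\end{equation}
We check \eqref{crit} for $\nu^2=-r\le0$. In the odd case
\[
\tfrac14\re(a\bar b)=r^3+1723r^2+493876r+481600,\qquad \tfrac1{16}|c|^2=r^2+404r+1600 .
\]
In the even case
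\begin{align*}
\tfrac1{32}\re(a\bar b)&=663r^4+819382r^3+219345999r^2+2314286448r+6119700928,\\
|c|^2&=9r^4+51375r^3+19188487r^2+282305125r+1023872004 .
\end{align*}
In both cases \eqref{crit} holds coefficient by coefficient.

It also holds for large $|\nu|$ with $\re\nu\ge0$. In the odd case $a/b\to\frac14$ and $c/b\to0$. In the even case $a/b=32/(\nu+\frac{221}3+O(1/\nu))$ and $c/b\sim1/\nu$. By \eqref{pos} and the argument principle, $E$ and $a$ have the same number of zeros in the half-plane.

The odd $a$ has none, by the Routh--Hurwitz criterion. The even $a$ has signs $+,-,+,-,+$ at $-\infty,-20,-4,0,+\infty$, so it has exactly one. Finally, $(a/32,b,c)$ is approximately $(-881,-57237,-2305)$ at $\nu=2.4$ and $(159,9590,390)$ at $\nu=2.5$. So \eqref{crit} holds at both points, and by \eqref{pos} the real function $E_{\rm e}$ changes sign between them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
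\emph{Upper bound.} Take a finite-dimensional, scaling-invariant space of admissible solutions of one parity and one degree, and let $\mathbf m$ be the matrix exponent. Putting $\mathbf m$ in triangular form and using Lemma \ref{tail} gives $u_k=\hat u_k(\mathbf m)u_{k_0-2}$ for $k\ge k_0-2$.

The vectors $f_k$ generate the whole coordinate space as a $\mathbb C[\mathbf m]$-module, because the components of $\hat q$ are linearly independent. So this space is already generated by $f_1,f_3$ in the odd case and by $f_0,f_2,f_4$ in the even case. These generators satisfy the square system formed by the rows $k<k_0$ of \eqref{frec}, whose entries are holomorphic in $m$. By the Smith normal form, the dimension is at most the order of vanishing of the determinant.

Restoring the factors $W_k$ in the unknowns and in the rows, this determinant is a nonzero constant times
\[
\nu(\nu-1)(\nu-2)E_{\rm o}\quad\text{(odd)},\qquad (\nu+1)\nu(\nu-1)(\nu-3)E_{\rm e}\quad\text{(even)} .
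\]
By Lemma \ref{zeros}, the admissible solutions with $\re\nu\ge0$ span at most $3+4=7$ dimensions. Three of them give $(\varphi_s,\varphi_t)=0$. They are the Galilean boosts $Q=\tau\cos\theta$ and $Q=\tau\sin\theta$, and the rotation $Q=P_\theta$; the corresponding $f$ are multiples of $1-5w^2$, $w$ and $1-7w^2$. By Lemma \ref{adm}, the eigenvalues with $\re\Lambda\ge0$ have total algebraic multiplicity at most $4$.

\emph{Four eigenvalues.} The solutions $t\p_tU^*+(0,\omega^*)$, $\p_tU^*$ and $\p_sU^*$ give eigenvectors in $\mc X$ for $\Lambda=0$, $1$ and $\frac32$.

At $\nu=\nu_*$ there is a nonzero even solution of \eqref{frec} with tail in $\mathfrak H$. Its series converges for $|w|<1$ and solves $\mathfrak Lf=0$. If the exponent $\mu-1\notin\mathbb Z$ were present, \cite{FO} would give $f_k\sim ck^{-\mu}$ and $u_k\sim c'k$ with $c'\ne0$, which is not in $\mathfrak H$. So the solution is admissible. By \eqref{far}, $\psi_s\to0$. By \eqref{Qphi}, with $\Lambda_*=\nu_*/2$,
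\begin{equation}\label{decay}
|\p_s^j\p_t^l\varphi|\le C_{jl}\,\rho^{-\Lambda_*-l-3j/2}\qquad(l\le1).
\end{equation}
Moreover $\varphi\not\equiv0$, since $\tau^\mu\cos\theta$ solves the linearization of \eqref{Peq} only for $\mu\in\{0,1\}$. As $\varphi$ is even, we have an antisymmetric eigenvector in $\mc X$. Proposition \ref{qc} provides $\eta$.
\end{proof}

\section{Nonlinear Stability}
Let $\mathsf P$ be the spectral projection onto the four eigenvectors. We measure $\mathsf Pv$ by the Euclidean norm in this basis. Constants below are independent of $\delta$ and $\tau_0$.

\subsection{Nonlinear Estimates}
Fix an even cutoff $\chi_1$ with $\chi_1=1$ on $[-\frac12,\frac12]$ and support in $(-1,1)$. Let $U^1$ be a solution with $\nm{U^1-U^a}_{4,\ul}\le\varepsilon$ on a time interval where $\tau\le2\tau_0$. We compare it with $U^2$ in two cases:
\begin{itemize}
\item $U^2=U^a$, with $k=4$ and $\iota=1$;
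\item $U^2$ is a second such solution, with $k=3$ and $\iota=0$.
\end{itemize}
Put $V=(\tk,\tw)=U^1-U^2$, and let $v\in\mc X$ be the rescaling \eqref{resc} of $\chi_1V$.

\begin{prop}\label{nonl}
If $\varepsilon'=\varepsilon+\tau_0^{1/8}$ is small, then
\begin{gather}
\frac{dN_k^2}{d\vs}\le-\frac25N_k^2+C\nm v_{\mc X}^2+C\iota\tau,\label{n1}\\
\frac{dv}{d\vs}=\mc Lv+F,\qquad\nm F_{\mc X}\le C\varepsilon'N_k+C\iota\tau^{1/2}.\label{n2}
\end{gather}
In the first case, also
\begin{equation}\label{n3}
\frac{dN_*^2}{d\vs}\le C\tau^{-\eta}(N_4^2+\tau).
\end{equation}
\end{prop}
\begin{proof}
The difference solves \eqref{lin} with $\sigma=\sigma^1$ and $H=\psi\kappa^2_s+2\psi_s\kappa^2+\iota\mc E$. Here superscripts are labels, $\psi=\sigma^1-\sigma^2$, and
\begin{equation}\label{psid}
-\psi_{ss}+(\kappa^1)^2\psi=(\omega^1+\omega^2)\tw-\sigma^2(\kappa^1+\kappa^2)\tk .
\end{equation}
In both cases $\nm{\rho^{3/2}\kappa^2}_{k+1,\ul}\le C$. So Propositions \ref{green} and \ref{tens} give
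\[
\nm{\rho^2H}_{k,3/4}\le C\nm V_{k-1,3/8}+C\iota\tau^{1/2}.
\]
Where $\chi_1\ne1$ we have $\rho\simeq1$. By interpolation, for every $\vartheta>0$,
\[
\nm V_{k-1,3/8}\le\nm{\chi_1V}_{k-1,1/4}+C\tau^{1/8}N_k\le(\vartheta+C\tau^{1/8})N_k+C_\vartheta\nm v_{\mc X}.
\]
Now Lemma \ref{energy} gives \eqref{n1} and \eqref{n3}.

For \eqref{n2}, note that a source $H'$ in the equation for $\tw$ contributes $\nm{\rho^2H'}_{2,5/4}$ to $\nm F_{\mc X}$. There are four kinds of terms.
\begin{enumerate}
\item The error $\mc E$ contributes $C\iota\tau^{1/2}$.
\item Commutators with $\chi_1$ are supported where $\rho\simeq1$, and contribute $C\tau N_k$.
\item Replacing $\sigma^1,\kappa^2$ by $\sigma^*,\kappa^*$ changes the coefficients by a relative amount $O(\varepsilon+\rho^{1/2})$, by \eqref{sig}. This contributes $C(\varepsilon+\tau^{1/2})\nm V_{3,1/4}$.
\item We must replace $\chi_1\psi$ by the tension $\Psi$ that \eqref{linH} assigns to $\chi_1V$. By \eqref{psid}, $(-\p_s^2+\kappa^{*2})(\chi_1\psi-\Psi)$ consists of terms of relative size $\varepsilon+\rho^{1/2}$ and a commutator supported where $\rho\simeq1$. Since $\rho^{1/2}(\tau/\rho)^{1/8}\le C\tau^{1/8}$, Proposition \ref{green} gives $\nm{(\chi_1\psi-\Psi)/\rho}_{3,3/8}\le C\varepsilon'N_k$.\qedhere
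\end{enumerate}
\end{proof}

\subsection{Shooting Argument}
We first choose $U_0$ and an unstable direction $\mathbf e$. The identity $(e^{i\theta^*})_{tt}=(\sigma^*e^{i\theta^*})_{ss}$ shows that $\frac d{dt}\mc C(U^a)$ is bounded, so $\mc C(U^a(-\tau_0))=O(\tau_0)$. The direction of the tangent is not constant on $1<|s|<\pi$. Hence the derivative of $\mc C$ is onto already for variations of $(\theta,\omega)$ supported there, uniformly in $\tau_0$. The implicit function theorem gives a smooth symmetric $U_0\in\mc D$ that differs from $U^a(-\tau_0)$ by an $O(\tau_0)$ variation of this kind. It also shows that $\mc D$ is a submanifold near $U_0$.

With $\varphi$ as in \eqref{decay}, consider $\tau_0^{\Lambda_*}((\chi_1\varphi)_s,\chi_1\varphi_t)$ at $t=-\tau_0$. By \eqref{decay}, the derivative of $\mc C$ in this direction is $O(\tau_0^{1/2})$. Adding an antisymmetric correction of that size, supported in $|s|>1$, gives a smooth antisymmetric $\mathbf e\in T_{U_0}\mc D$. Let $\mc G$ be a closed complement of $\mathbf e$ in the tangent space of $\mc H$ that contains all symmetric pairs. Norms of data are taken at $\tau=\tau_0$.

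\begin{prop}\label{exist}
Let $\tau_0$ be small, and let $\mathbf g\in\mc G$ satisfy $\nm{\mathbf g}_{4,\ul}\le\tau_0$. There is $\alpha=O(\tau_0^\eta)$ such that the solution with datum $U_0+\mathbf g+\alpha\mathbf e$ stays $C\tau_0^{\eta/2}$-near the profile and satisfies Theorem \ref{thmN}(3). If $\mathbf g$ is symmetric, one can take $\alpha=0$.
\end{prop}
\begin{proof}
For $\mathbf x=(x_1,x_2,x_3,\alpha)\in\R^4$ put
\[
\tau_1=(1+x_1)\tau_0,\qquad s_*=x_2\tau_0^{3/2},\qquad\gamma=1+x_3 .
\]
Write $(\kappa_0,\omega_0)=U_0+\mathbf g+\alpha\mathbf e$. Let $U^1$ be the solution equal to $(\kappa_0,\gamma\omega_0)(\cdot+s_*)$ at time $-\tau_1$. It is obtained from the solution with datum $(\kappa_0,\omega_0)$ by symmetries of \eqref{sys}, and its time $0$ corresponds to $T=\gamma\tau_1-\tau_0$.

Take $U^2=U^a$. By \eqref{symbol}, in the norm $\nm\cdot_{4,\ul}$,
\[
V(-\tau_1)=x_1\tau_0\p_tU^a+x_2\tau_0^{3/2}\p_sU^a+x_3(0,\omega^a)+\alpha\mathbf e+O(|\mathbf x|^2+\tau_0).
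\]
Hence, initially,
\begin{equation}\label{init}
\mathsf Pv=A\mathbf x+O(|\mathbf x|^2+\tau_0^{1/4}|\mathbf x|+\tau_0),
\end{equation}
where $A$ is invertible and independent of $\tau_0$. We restrict $\mathbf x$ to the ellipsoid $\mc B=\{|A\mathbf x|\le2\tau_0^\eta\}$. Then initially $N_4\le C\tau_0^\eta$ and $N_*\le C\tau_0^{\eta/2}$.

\emph{Bootstrap.} Let $\varepsilon=\tau_0^{\eta/4}$. Consider an initial time interval on which $|\mathsf Pv|\le3\tau^\eta$ and $\nm V_{4,\ul}\le\varepsilon$, and let $Z$ be the supremum of $\tau^{-\eta}N_4$ on it. By Duhamel's formula for \eqref{n2} and Theorem \ref{thmL},
\[
\nm{(1-\mathsf P)v}_{\mc X}\le C(1+\varepsilon'Z)\tau^\eta .
\]
Since $\eta<\frac15$, \eqref{n1} gives $Z\le C(1+\varepsilon'Z)$, and so $Z\le C$. Then \eqref{n3} gives
\begin{equation}\label{bounds}
N_4\le C\tau^\eta,\qquad\nm V_{4,\ul}\le CN_*\le C\tau_0^{\eta/2}\ll\varepsilon .
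\end{equation}
Thus the solution exists and obeys \eqref{bounds} as long as $|\mathsf Pv|\le3\tau^\eta$.

\emph{Exit.} The four eigenvalues are nonnegative. So when $|\mathsf Pv|=\tau^\eta$, \eqref{n2} gives
\[
\frac d{d\vs}\big(\tau^{-2\eta}|\mathsf Pv|^2\big)\ge2\eta-C\varepsilon'>0 .
\]
Suppose that every $\mathbf x\in\mc B$ had a first time at which $|\mathsf Pv|\ge\tau^\eta$. By the last inequality, this time would depend continuously on $\mathbf x$. On $\p\mc B$ it is the initial time, by \eqref{init}. The direction of $\mathsf Pv$ at that time would be a continuous map $\mc B\to\mathbb S^3$ whose restriction to $\p\mc B$ is homotopic to $A\mathbf x/|A\mathbf x|$. This is impossible. So for some $\mathbf x\in\mc B$, \eqref{bounds} holds up to $t=0$. If $\mathbf g$ is symmetric, we argue in the same way with $x_2=\alpha=0$ and the two symmetric eigenvectors.

\emph{Conclusion.} By \eqref{symbol}, undoing the dilation $\gamma=1+O(\tau_0^\eta)$ costs $O(\tau_0^\eta)$ in $\nm\cdot_{4,\ul}$. This gives Definition \ref{near}. The bound on $N_4$ and Lemma \ref{calc} give the estimate in Theorem \ref{thmN}(3). The bound on $N_*$ gives $\rho^{3/2}|\tk|+\rho|\tw|\le C\rho^{\eta/2}$. Hence $\theta(s,t)$ converges for $s\ne0$ as $t\to0$, and $\int_{|s|\le\ell}|\tk|\le C(\tau+\ell^{2/3})^{\eta/2}$. So the limit has the same jump as $\theta^*(\cdot,0)$, namely $4\arctan\sqrt5$.
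\end{proof}

\subsection{Difference Estimates}

\begin{prop}\label{uniq}
Let $\delta$, and then $\tau_0$, be small. For $i=1,2$, suppose that $|\alpha_i|+\nm{\mathbf g_i}_{4,\ul}\le\delta$ and that the solution with datum $U_0+\mathbf g_i+\alpha_i\mathbf e$ stays $\delta$-near the profile. Then
\[
|\alpha_1-\alpha_2|\le C\nm{\mathbf g_1-\mathbf g_2}_{3,1/4}.
\]
\end{prop}
\begin{proof}
Let $(T_i,s_i)$ be the parameters in Definition \ref{near}, with $T_2\le T_1$. Let $U^i$ be the solutions translated by them. Both are defined on $[t_1,0)$, where $t_1=-\tau_0-T_2$, and Proposition \ref{nonl} applies with $\iota=0$ and $\varepsilon=\delta$. Write $\vs_1=-\log|t_1|$.

By Lemma \ref{calc}, $N_3\le C\delta$. Hence $Z=\sup_{\vs\ge\vs_1}e^{-(\vs-\vs_1)/2}N_3$ is finite. Let $\mathsf P_+$ project onto the eigenvalues $1,\Lambda_*,\frac32$. Since $v$ is bounded, we may integrate these components of \eqref{n2} backward from $\vs=\infty$. The semigroup is bounded on the range of $1-\mathsf P_+$, and we integrate that component forward. This gives
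\[
|\mathsf P_+v|\le C\varepsilon'Ze^{(\vs-\vs_1)/2},\qquad\nm{(1-\mathsf P_+)v}_{\mc X}\le C\big(N_3(\vs_1)+\varepsilon'Z\big)e^{(\vs-\vs_1)/2}.
\]
By \eqref{n1}, $Z\le C(N_3(\vs_1)+\varepsilon'Z)$. Therefore
\begin{equation}\label{cone}
|\mathsf P_+v(\vs_1)|\le C\varepsilon'N_3(\vs_1).
\end{equation}

Set
\[
\ell=\frac{|T_1-T_2|}{\tau_0}+\frac{|s_1-s_2|}{\tau_0^{3/2}}+|\alpha_1-\alpha_2| .
\]
For $\tau\simeq\tau_0$, equation \eqref{sys} and Proposition \ref{tens} show that $\tau_0\p_t(U^1-U^a)$ and $\tau_0^{3/2}\p_s(U^1-U^a)$ are $O(\varepsilon')$ in $\nm\cdot_{3,1/4}$. Integrating along the two translations, we obtain in this norm
\[
V(t_1)=(T_1-T_2)\p_tU^a+(s_1-s_2)\p_sU^a+(\alpha_1-\alpha_2)\mathbf e+O\big(\varepsilon'\ell+\nm{\mathbf g_1-\mathbf g_2}_{3,1/4}\big).
\]
After rescaling, the three displayed vectors are the eigenvectors in the range of $\mathsf P_+$, up to errors $O(\varepsilon')$. So \eqref{cone} gives $\ell\le C\varepsilon'\ell+C\nm{\mathbf g_1-\mathbf g_2}_{3,1/4}$, and the first term on the right is absorbed.
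\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN}]
Fix $\delta$ as in Proposition \ref{uniq}, and take $\tau_0$ so small that $C\tau_0^{\eta/2}\le\delta/2$. By Propositions \ref{exist} and \ref{uniq}, for each small $\mathbf g\in\mc G$ there is exactly one $\alpha=\mathfrak h(\mathbf g)$ with $|\alpha|\le\delta/2$ for which the solution stays $\delta$-near the profile. The function $\mathfrak h$ is Lipschitz and vanishes at symmetric $\mathbf g$. The corresponding solution is the one constructed in Proposition \ref{exist}. Thus, near $U_0$,
\[
\mc M=\{U_0+\mathbf g+\mathfrak h(\mathbf g)\mathbf e\}.
\]
This proves (1), (3) and the first half of (2).

Finally, $\mathbf e$ is tangent to $\mc D$ at $U_0$. Choose a chart of $\mc D$ near $U_0$ in which one family of coordinate lines has tangents close to $\mathbf e$. After shrinking $\mc U$, the Lipschitz function $\alpha-\mathfrak h(\mathbf g)$ increases along these lines with slope at least $\frac12$. Its zero set $\mc M\cap\mc D$ is therefore a Lipschitz graph in the chart.
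\end{proof}

\end{document}
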